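\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand\forms{\mathcal{C}}
\newcommand\moduli{\mathcal{M}}
\newcommand\Mhat{\widehat{\mathcal{M}}}
\newcommand\HH{\mathcal{H}}
\newcommand\A{\mathcal{A}}
\newcommand\E{\mathcal{E}}
\newcommand\RR{\mathcal{R}}
\newcommand\PGamma{P\Gamma}
\newcommand\w{\omega}
\newcommand\wbar{{\bar\omega}}
\newcommand\F{\mathbb{F}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\ch{\C H}
\newcommand\cp{\C P}
\newcommand\rp{\R P}
\newcommand\PO{\mathrm{PO}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Or{\mathrm{O}}
\newcommand\PGL{\mathrm{PGL}}
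\newcommand\bs{\backslash}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Moduli of Real Cubic Threefolds]{Hyperbolic geometry and moduli of real cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Allcock, Carlson and Toledo uniformized the moduli space of stable real cubic surfaces by gluing real loci in a complex ball quotient along an orthogonal hyperplane arrangement. We allow any arrangement of mirrors of complex reflections, and give a necessary and sufficient condition for the glued space to be a real hyperbolic orbifold. We then extend their two uniformization theorems to cubic threefolds. The moduli space of stable real cubic threefolds is the complement of a geodesic hypersurface in the quotient of $H^{10}$ by an explicit congruence subgroup of $\PO(10,1;\Z)$. This single arithmetic orbifold contains all nine components of the moduli space of smooth real cubic threefolds. After the chordal cubics are blown up, the real moduli space becomes the quotient of $H^{10}$ by a nonarithmetic lattice, of covolume $2501\pi^5/36741600$. For real plane quartics the gluing does not give an orbifold.
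\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

This paper concerns the geometry of the moduli space of real cubic threefolds in $\rp^4$, and the general question of when the real locus of a complex ball quotient is a real hyperbolic orbifold. Allcock, Carlson and Toledo \cite[Theorems 1.1 and 1.2]{ACT-real} proved that each component of the moduli space of smooth real cubic surfaces is an open subset of an arithmetic quotient of $H^4$, and that the moduli space of stable real cubic surfaces is a nonarithmetic quotient of $H^4$. Their gluing argument, and its generalization by de Gaay Fortman \cite{dGF}, require the hyperplanes representing the discriminant to be orthogonal wherever they meet. We replace this hypothesis by a necessary and sufficient condition. The discriminant of cubic threefolds is not orthogonal, but it satisfies the condition, and we obtain both theorems for threefolds. In contrast with the case of surfaces, one arithmetic group serves for all the components.

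We write $P\forms$ for the projective space of complex cubic forms in five variables, $P\forms_0$ for the set of smooth cubics, and $P\forms_s$ for the set of cubics that are stable under $G=\PGL(5,\C)$. The stable cubics are those with singularities of types $A_1,\dots,A_4$ only \cite{allcock}. A superscript $\R$ indicates real points, and the real moduli spaces are $\moduli_0^\R=G^\R\bs P\forms_0^\R$ and $\moduli_s^\R=G^\R\bs P\forms_s^\R$. By a theorem of Krasnov \cite{krasnov}, $\moduli_0^\R$ has nine components.

Let $L=\Z^{10,1}$ be the lattice with diagonal form $[-1,1,\dots,1]$, and $H^{10}$ the space of negative lines in $L\otimes\R$. We write $\bar v$ for the image of $v\in L$ in $L/3L\cong\F_3^{11}$. Fix a maximal totally isotropic subspace $N\subset L/3L$. It has dimension $5$, and all choices are equivalent under $\Or(L)$. Let $\PGamma_N$ be its stabilizer in $\PO(L)$.

\begin{theorem}
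\label{thm-stable}
There is a homeomorphism
\[
\moduli_s^\R\cong\PGamma_N\bs(H^{10}-\HH_c^\R),
\]
where $\HH_c^\R$ is the union of the pairwise disjoint hyperplanes $r^\perp$ with $r\in L$, $r^2=1$ and $\bar r\in N^\perp$. It restricts to an isomorphism of real analytic orbifolds
\[
\moduli_0^\R\cong\PGamma_N\bs(H^{10}-\HH^\R),
\]
where $\HH^\R$ is the union of the following subspaces, for $r,u,v\in L$:
\begin{enumerate}
\item[(a)] $r^\perp$, where $r^2=1$;
\item[(b)] $r^\perp$, where $r^2=3$ and $\bar r\in N$;
\item[(c)] $u^\perp\cap v^\perp$, where $u^2=v^2=2$, $u\cdot v=-1$ and $\bar u-\bar v\in N$.
\end{enumerate}
\end{theorem}

So the hyperbolic structure on $\moduli_s^\R$ is incomplete. The missing points come from the chordal cubics, the secant varieties of rational normal quartic curves. As in the complex theory \cite{ACT-three}, we blow up $P\forms$ along the chordal cubics and write $Y$ for the stable locus of the blowup. Then $\Mhat_s^\R=G^\R\bs Y^\R$ contains $\moduli_s^\R$ as a dense open set.

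\begin{theorem}
\label{thm-blowup}
The space $\Mhat_s^\R$ is homeomorphic to $\PGamma^\R\bs H^{10}$ for a nonarithmetic lattice $\PGamma^\R\subset\PO(10,1)$ of covolume
\[
\frac{2501\,\pi^5}{36741600}.
\]
This lattice can be represented by matrices over $\Z[\sqrt3]$, and their traces generate $\Q(\sqrt3)$. The homeomorphism identifies the real analytic orbifold $\moduli_0^\R$ with $\PGamma^\R\bs(H^{10}-\HH')$, for an invariant union $\HH'$ of geodesic subspaces of dimensions $8$ and $9$.
\end{theorem}

Now we describe the general result. Let $\Gamma'$ be any lattice in the full isometry group of $\ch^n$, $n\geq2$, and $\Gamma$ its holomorphic subgroup. Let $\A$ be the set of anti-involutions (antiholomorphic involutions) in $\Gamma'$, assumed nonempty. The fixed-point set $H_\alpha$ of $\alpha\in\A$ is a copy of $H^n$. Let $\RR\subset\Gamma$ be any set of complex reflections invariant under conjugation by $\Gamma'$, and call their fixed hyperplanes \emph{mirrors}. For a point or subspace $x$ of $\ch^n$, let $W_x$ be the finite group generated by the elements of $\RR$ that fix $x$ pointwise. The \emph{glued space} is
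\begin{equation}
\label{eq-glued}
M=\Gamma\Big\bs\Bigl(\coprod_{\alpha\in\A}H_\alpha\Bigr)\Big/\sim,
\qquad (x,\alpha)\sim(x,\beta)\iff\beta\in\alpha W_x,
\end{equation}
with its path metric. For orthogonal arrangements this definition is de Gaay Fortman's \cite{dGF}, abstracted from \cite{ACT-real}. We say that $M$ is a hyperbolic orbifold if it is locally isometric to quotients of $H^n$ by finite groups.

A \emph{real flat} is a pair $(F,\beta)$, where $F$ is an intersection of mirrors, of complex codimension two, and $\beta\in\A$ preserves $F$. The complex lines normal to $F$ at a fixed point of $\beta$ form a $2$-sphere. On it $W_F$ acts by rotations and $\beta$ by a reflection. Together they generate a finite subgroup of $\Or(3)$, which we call the \emph{point group} of the flat. In \S\ref{subsec-dim-two} we also attach to the flat a positive integer $k$. It is the order of a group of extra rotations, and equals $1$ if $W_F$ is the whole pointwise stabilizer of $F$ in $\Gamma$. We write $O_h$ for the symmetry group of the cube, and $D_{mh}$, $m\geq2$, for the prism group, the Coxeter group of type $A_1\times I_2(m)$.

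\begin{theorem}
\label{thm-criterion}
The glued space $M$ is a hyperbolic orbifold if and only if
\begin{enumerate}
\item no real flat has point group $O_h$, and
\item $m+1$ divides $2k$ for every real flat with point group $D_{mh}$.
\end{enumerate}
In that case $M$ has finitely many components, and each is the quotient of $H^n$ by a lattice in $\PO(n,1)$.
\end{theorem}

For an orthogonal arrangement the rotation subgroup of every point group is cyclic, so both conditions are vacuous. Thus theorem~\ref{thm-criterion} contains the gluing theorems of \cite{ACT-real} and, for $n\geq2$, of \cite{dGF}. Two more applications appear in section~\ref{sec-other}. The moduli space of stable real binary forms of degree $12$ is an arithmetic quotient of $H^9$, while the six components of the moduli space of smooth real plane quartics glue to a space that is not a hyperbolic orbifold. We do not determine which chambers of $H^{10}-\HH^\R$ belong to which of the nine types of real cubic threefold, nor the volumes of the individual components.

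\medskip
Our starting point is the complex ball quotient found by Allcock, Carlson and Toledo \cite{ACT-three} and by Looijenga and Swierstra \cite{LS}, recalled in section~\ref{sec-complex}. In section~\ref{sec-real-loci} we describe $M$ locally by means of the invariant theory of complex reflection groups. The main observation there is that crossing the mirror of a reflection of odd order does not change the conjugacy class of an anti-involution. This explains why only one group appears in theorem~\ref{thm-stable}. Section~\ref{sec-criterion} proves theorem~\ref{thm-criterion}, by finding the cone angles of $M$ from a count of reflections in the point groups. Theorem~\ref{thm-stable} is proved in sections~\ref{sec-stable}--\ref{sec-volume} and theorem~\ref{thm-blowup} in sections~\ref{sec-volume}--\ref{sec-nonarith}.

The earlier work on gluing begins with real cubic surfaces \cite{ACT-real} and real binary sextics \cite{ACT-sextics}. De Gaay Fortman \cite{dGF} carried out the construction for Hermitian lattices over CM fields, with the mirrors of the norm $1$ vectors, which are orthogonal wherever they meet. He obtained nonarithmetic lattices in every dimension $n\geq2$, and applied the method to binary quintics \cite{dGF-five}. Chu \cite{chu} studied a non-orthogonal case, binary octics, and proved that the stable real moduli space is not a hyperbolic orbifold. His obstruction is an instance of condition (1). Heckman and Rieken \cite{HR} uniformized the individual components of the moduli space of smooth real plane quartics, using Kond\=o's ball quotient \cite{kondo}. Hyperbolic cone structures on spaces of weighted points in $\rp^1$ were studied by Kojima, Nishi and Yamashita \cite{KNY} and by Fillastre \cite{fillastre}. The principle that a cone manifold is an orbifold as soon as it is one in codimension two is due to Thurston \cite[\S4]{thurston-shapes}. For the topology of real cubic threefolds we refer to \cite{krasnov} and \cite{FK}.

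\section{Moduli of complex cubic threefolds}
\label{sec-complex}

This section states the results that we take from the complex theory, and adds three simple lemmas.

\subsection{The lattice and the period map}
Let $\w=e^{2\pi i/3}$, $\E=\Z[\w]$ and $\theta=\w-\wbar=\sqrt{-3}$. Let $\Lambda$ be the free $\E$-module with basis $b_0,\dots,b_{10}$ and Hermitian form $h$, linear in its first argument, with inner product matrix
\begin{equation}
\label{eq-gram}
(3)\oplus
\begin{pmatrix}3&\theta&0&0\\ \bar\theta&3&\theta&0\\ 0&\bar\theta&3&\theta\\ 0&0&\bar\theta&3\end{pmatrix}^{\oplus2}
\oplus\begin{pmatrix}0&\theta\\ \bar\theta&0\end{pmatrix}.
\end{equation}
It has signature $(10,1)$ and determinant $3\cdot9\cdot9\cdot(-3)=-3^6$, and $h$ takes values in $\theta\E$. We write $\Lambda=\E b_0\oplus\Lambda_{10}$. The space of negative lines in $\Lambda\otimes_\E\C$ is $\ch^{10}$. We write $\PGamma$ for the projective isometry group of $\Lambda$, and $\PGamma'$ for the group obtained by also allowing antilinear isometries. An example is the antilinear involution
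\begin{equation}
\label{eq-chi}
\chi:b_j\mapsto(-1)^jb_j\qquad(j=0,\dots,10).
\end{equation}

A \emph{root} is a vector $r\in\Lambda$ with $h(r,r)=3$. It is \emph{nodal} if $h(\Lambda,r)=\theta\E$ and \emph{chordal} if $h(\Lambda,r)=3\E$; there are no other possibilities. We write $\HH_\Delta$ and $\HH_c$ for the unions of the mirrors $r^\perp\subset\ch^{10}$ of the nodal and of the chordal roots, and $\HH=\HH_\Delta\cup\HH_c$.

If $f$ is a smooth cubic form, then the primitive middle cohomology of the cubic fourfold $f+x_5^3=0$ is an $\E$-module, with $\w$ acting through $\sigma:x_5\mapsto\w x_5$. With a Hermitian form proportional on the diagonal to the cup product, it is isometric to $\Lambda$. Its tensor product with $\C$ over $\E$ is identified with the $\w$-eigenspace of $\sigma$ by projection. The period map sends $f$ to the negative line $H^{3,1}$ in this eigenspace.

\begin{theorem}[\cite{ACT-three}; see also \cite{LS} and, for (3), \cite{zheng}]
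\label{thm-complex}
\leavevmode
\begin{enumerate}
\item $Y$ is smooth and $G$ acts properly on it. It is the disjoint union of $P\forms_s$ and a divisor $E$. The points of $E$ are the pairs consisting of a chordal cubic and an unordered $12$-tuple on its singular curve, with all multiplicities at most $5$. The closure $\Delta$ of $P\forms_s-P\forms_0$ meets $E$ where the $12$-tuple has a multiple point.
\item The period map extends to an isomorphism of analytic spaces $G\bs Y\to\PGamma\bs\ch^{10}$, under which $E$ corresponds to $\HH_c$ and $\Delta$ to $\HH_\Delta$. The chordal mirrors form one $\PGamma$-orbit.
\item This isomorphism restricts to an isomorphism of complex orbifolds $G\bs P\forms_0\to\PGamma\bs(\ch^{10}-\HH)$.\qed
\end{enumerate}
\end{theorem}

\subsection{Mirrors, stabilizers and complex conjugation}
Reducing $h/\theta$ modulo $\theta$ gives an alternating form on $\Lambda/\theta\Lambda\cong\F_3^{11}$. By \eqref{eq-gram} its radical is spanned by the image of $b_0$. Roots are primitive, since all norms are divisible by $3$. A root is chordal exactly when its image lies in the radical.

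\begin{lemma}
\label{lem-mirrors}
The pointwise stabilizer in $\PGamma$ of a nodal mirror has order $3$, and that of a chordal mirror has order $6$. Distinct chordal mirrors are disjoint. A chordal mirror is orthogonal to every nodal mirror that it meets.
\end{lemma}

\begin{proof}
An isometry of $\Lambda$ fixing the mirror of a root $r$ pointwise acts on $\Lambda\cap r^\perp$ by a unit, which we may take to be $1$. It is then $x\mapsto x-(1-\zeta)h(x,r)r/3$ for a unit $\zeta$. This formula preserves $\Lambda$ just if $(1-\zeta)h(\Lambda,r)\subset3\E$. That holds for all $\zeta$ if $r$ is chordal, and exactly for $\zeta^3=1$ if $r$ is nodal.

Suppose the mirrors of a chordal root $r$ and a root $s$ are distinct and meet. Then $r$ and $s$ span a positive-definite plane, so $|h(r,s)|<3$, and hence $h(r,s)=0$. If $s$ were chordal too, then $\E r\oplus\E s$ would be an orthogonal summand of $\Lambda$, and the radical would have dimension at least $2$.
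\end{proof}

\begin{lemma}
\label{lem-generic}
General points of the irreducible divisors $\Delta$ and $E$ have trivial stabilizer in $G$.
\end{lemma}

\begin{proof}
The stabilizer of a point of $E$ is the subgroup of $\PGL(2,\C)$ preserving the $12$-tuple, which in general is trivial. A general point of $\Delta$ is a cubic $x_0q+c$ with a single node, where $q$ and $c$ are forms in $x_1,\dots,x_4$ cutting out a general canonical curve of genus $4$. An automorphism of the cubic fixes the node, so it acts on this curve, necessarily trivially. Therefore it can be represented by a substitution that fixes $x_1,\dots,x_4$ and sends $x_0$ to $ax_0+\ell(x_1,\dots,x_4)$. Comparing coefficients gives $\ell q+c=ac$, so $a=1$ and $\ell=0$.
\end{proof}

We write $\kappa$ for complex conjugation on projective space, on $Y$, and on $G\bs Y$.

\begin{lemma}
\label{lem-conjugation}
The period map identifies $\kappa$ with the involution of $\PGamma\bs\ch^{10}$ induced by the antiholomorphic elements of $\PGamma'$.
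\end{lemma}

\begin{proof}
Let $f$ be smooth. Complex conjugation of $\cp^5$ carries the fourfold of $f$ to that of $\kappa f$. It preserves orientations and conjugates $\sigma$ to $\sigma^{-1}$, so it induces an antilinear isometry of the two $\E$-lattices. On the $\w$-eigenspaces this isometry is pullback followed by complex conjugation of cohomology classes, so it preserves $H^{3,1}$. This proves the lemma for smooth cubics, and the rest follows by continuity.
\end{proof}

\section{Real loci of ball quotients}
\label{sec-real-loci}

In this section and the next, $\Gamma'$, $\Gamma$, $\A$ and $\RR$ are arbitrary, as in the introduction. We normalize $\ch^n$ so that each $H_\alpha$ has curvature $-1$.

\subsection{Finite reflection groups}
Let $V$ be a positive-definite Hermitian space of dimension $n$, and $W$ a finite group generated by complex reflections of $V$. The following is a standard consequence of Steinberg's theorem; the use of semi-invariants is as in \cite{cohen}.

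\begin{lemma}
\label{lem-steinberg}
Suppose $W$ is generated by a conjugation-invariant set $S$ of complex reflections. Then the stabilizer of any $v\in V$ is generated by the elements of $S$ that fix $v$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.5]{steinberg} the stabilizer is generated by reflections. So it is enough to show that a reflection $s\in W$ with mirror $D$ is a product of elements of $S$ with mirror $D$. Let $f$ be the product of linear forms defining the distinct $W$-translates of $D$, and define a character $\delta$ by $f\circ w=\delta(w)f$. If $t\in W$ is a reflection, then $\delta(t)=\det t$ when its mirror is a translate of $D$, and $\delta(t)=1$ otherwise. (Restrict to the mirror of $t$ the product of those factors of $f$ that do not vanish on it.) Hence $\delta(W)$, which contains $\det s$, is generated by the determinants of the elements of $S$ with mirror $D$. This suffices, because $\det$ is injective on the pointwise stabilizer of $D$.
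\end{proof}

Now let $\alpha$ be an antiunitary map of $V$ that normalizes $W$ and has $\alpha^2\in W$. We define
\[
K(W,\alpha)=\bigcup_\beta V^\beta,
\]
where $\beta$ runs over the involutions in the coset $\alpha W$ and $V^\beta$ is the fixed space of $\beta$.

\begin{lemma}
\label{lem-real-locus}
\leavevmode
\begin{enumerate}
\item There is an isomorphism $W\bs V\cong\C^n$, given by homogeneous polynomials, under which $\alpha$ becomes complex conjugation. The preimage of $\R^n$ in $V$ is $K(W,\alpha)$. In particular, $\alpha W$ contains an involution.
\item If $W$ is generated by reflections of odd order, then all the involutions in $\alpha W$ are conjugate under $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Chevalley--Shephard--Todd theorem the invariant ring of $W$ is a polynomial ring. The map $f\mapsto\overline{f\circ\alpha}$ is an antilinear involution of it that preserves degrees. Choosing homogeneous generators fixed by this involution gives the isomorphism. The image of $K(W,\alpha)$ is a closed subset of $\R^n$. Suppose $v$ lies over $\R^n$ and on no mirror. Then some $\beta\in\alpha W$ fixes $v$, and $\beta^2=1$ because $v$ has trivial stabilizer in $W$. The images of such $v$ are dense in $\R^n$, since the mirrors map into a complex hypersurface. This proves (1).

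In (2), taking determinants shows that every reflection in $W$ has odd order. Let $\Omega\subset\R^n$ consist of the images of the points of $K(W,\alpha)$ that lie on at most one mirror. Its complement lies in a subvariety of $\C^n$ of codimension at least $2$, so $\Omega$ is connected. Each conjugacy class of involutions $\beta\in\alpha W$ defines a nonempty closed subset of $\Omega$, namely its intersection with the image of $V^\beta$. These finitely many subsets cover $\Omega$, so it remains to show that they are disjoint. If two of them meet, then the two classes have representatives $\beta$ and $\beta'$ fixing the same point $v$ over $\Omega$. The stabilizer $W_v$ is cyclic of odd order. Therefore $\beta$ and $\beta'$ generate Sylow $2$-subgroups of $W_v\rtimes\langle\beta\rangle$, and are conjugate under $W_v$.
\end{proof}

\subsection{The local structure of $M$}
\label{subsec-local}
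We give the space $M$ of \eqref{eq-glued} the quotient topology. The distance between two points is the infimum of the total lengths of chains of paths in the $H_\alpha$ that join up in $M$ to connect them. The natural map $M\to\Gamma\bs\ch^n$ does not increase distances. We write $[x,\alpha]$ for the image of $(x,\alpha)$ in $M$.

Fix $(x,\alpha)$, and identify $\ch^n$ with the unit ball in $V=T_x\ch^n$, with $x$ at the origin. Then the stabilizer $\Gamma'_x$ acts by unitary and antiunitary maps. Let $U$ be a ball around $x$ that is disjoint from its translates by the elements of $\Gamma'-\Gamma'_x$. By lemma~\ref{lem-steinberg}, $W_y$ is the stabilizer of $y$ in $W_x$, for every $y\in U$. Put
\[
A=\{\gamma\in\Gamma_x:\gamma\alpha\gamma^{-1}\in\alpha W_x\}.
\]
Consider the pairs $(y,\beta)$ with $\beta\in\A\cap\alpha W_x$ and $y\in U\cap H_\beta$. They form an open set, saturated under $\sim$. Two of them with the same $y$ are equivalent, by the description of $W_y$. An element of $\Gamma$ carrying one such pair to another lies in $A$. Therefore
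\begin{equation}
\label{eq-local}
A\bs\bigl(K(W_x,\alpha)\cap U\bigr)
\end{equation}
is an open neighborhood of $[x,\alpha]$ in $M$. Each $H_\beta\cap U$ is a hyperbolic ball centered at $x$. So, with its path metric, \eqref{eq-local} is a ball in the hyperbolic cone over a finite piecewise spherical complex. This complex is also the link of the Euclidean cone $A\bs K(W_x,\alpha)$, which we call the \emph{tangent cone} of $M$ at $[x,\alpha]$.

\begin{lemma}
\label{lem-complete}
$M$ is complete, and has finite volume and finitely many components.
\end{lemma}

\begin{proof}
A compact subset of $\ch^n$ meets only finitely many $H_\alpha$. So $M\to\Gamma\bs\ch^n$ is proper, and completeness follows. Choose a torsion-free subgroup $\Gamma_1\subset\Gamma$ of finite index, normal in $\Gamma'$. Then $\Gamma_1\bs\coprod H_\alpha$ is the disjoint union of the fixed-point sets of finitely many involutions of the manifold $\Gamma_1\bs\ch^n$. This manifold is the union of a compact set and finitely many cusp neighborhoods, which we may choose compatibly with $\Gamma'/\Gamma_1$. In each cusp neighborhood, a fixed-point set consists of the vertical rays over a compact submanifold of dimension $n-1\geq1$. Cross sections shrink exponentially along these rays, and the remaining claims follow.
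\end{proof}

Let $\Gamma_\alpha$ be the centralizer of $\alpha$ in $\Gamma$, which is also the stabilizer of $H_\alpha$. Let $\HH_{\rm ev}$ be the union of the mirrors of the elements of $\RR$ of even order.

\begin{lemma}
\label{lem-odd}
The part of $M$ lying over $\ch^n-\HH_{\rm ev}$ is homeomorphic, by a local isometry, to
\[
\coprod_\alpha\Gamma_\alpha\bs(H_\alpha-\HH_{\rm ev}),
\]
where $\alpha$ runs over representatives of the $\Gamma$-conjugacy classes in $\A$.
\end{lemma}

\begin{proof}
If $x\notin\HH_{\rm ev}$ and $(x,\alpha)\sim(x,\beta)$, then by lemma~\ref{lem-real-locus}(2) the two pairs are already equivalent under $W_x\subset\Gamma$. So this part of $M$ is just the quotient of $\coprod_{\alpha\in\A}(H_\alpha-\HH_{\rm ev})$ by $\Gamma$.
\end{proof}

\section{The hyperbolic orbifold structure}
\label{sec-criterion}

In this section we prove theorem~\ref{thm-criterion}. We use two standard facts. First, an orbifold of constant curvature is determined by its path metric, in the sense that local isometries lift to charts \cite{lange}. Second, a connected complete spherical or hyperbolic orbifold of dimension $d\geq2$ is the quotient of $S^d$ or $H^d$ by a discrete group; see \cite[Proposition 13.3.2]{thurston-notes} or \cite[Chapter III.$\mathcal G$]{BH}.

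By a \emph{linear model} we mean a quadruple $(V,W,\alpha,A)$, with $V$ and $W$ as in section~\ref{sec-real-loci}, $\alpha$ an antiunitary involution normalizing $W$, and $A\supset W$ a finite unitary group normalizing both $W$ and $\alpha W$. We call it \emph{good} if its cone $A\bs K(W,\alpha)$ is isometric, as a cone, to the quotient of $\R^n$ by a finite subgroup of $\Or(n)$. By \S\ref{subsec-local}, $M$ is a hyperbolic orbifold if and only if the models of all its tangent cones are good.

\subsection{Reduction to dimension two}
Let $F\subset V$ be a complex subspace preserved by an involution $\beta\in\alpha W$, and write $W_F$ and $A_F$ for its pointwise stabilizers. By lemma~\ref{lem-steinberg}, applied to a general vector of $F$, the group $W_F$ is generated by reflections. For $a\in A_F$, the element $\beta a\beta a^{-1}$ of $W$ fixes $F$ pointwise. So $(F^\perp,W_F,\beta,A_F)$ is again a linear model. We call it a \emph{slice} of the original one.

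\begin{lemma}
\label{lem-slices}
A linear model of dimension $n\geq2$ is good if and only if all of its two-dimensional slices are good.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=2$ being trivial. Suppose $n\geq3$, and let $\Sigma$ be the link of $A\bs K(W,\alpha)$. It is compact, has dimension at least $2$, and is connected by lemma~\ref{lem-real-locus}(1). So it is a quotient of $S^{n-1}$ if and only if it is a spherical orbifold.

Let $y\in K(W,\alpha)$ be a unit vector, fixed by the involution $\beta\in\alpha W$. Near $y$, the set $K(W,\alpha)$ is the union of the spaces
\[
V^{\beta'}=\R y\oplus(y^\perp)^{\beta'},
\]
where $\beta'$ runs over the involutions in $\beta W_y$. Hence the tangent cone of $\Sigma$ at the image of $y$ is the cone of the slice $(y^\perp,W_y,\beta,A_y)$. A piecewise spherical complex is determined near a point by its tangent cone there. So the original model is good if and only if all these slices are good. Their two-dimensional slices are exactly those of the original model, because a nonzero subspace preserved by $\beta$ contains a unit vector fixed by $\beta$. The inductive hypothesis finishes the proof.
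\end{proof}

\subsection{Cone angles}
\label{subsec-dim-two}
Let $(V,W,\beta,A)$ be a linear model of dimension two. By lemma~\ref{lem-real-locus}, $W\bs K(W,\beta)$ is homeomorphic to $\R^2$, and its link is a circle. We write $\Theta$ for the length of this circle. The group $A/W$ acts on it by isometries. The action is faithful, because $A/W$ acts faithfully and holomorphically on $W\bs V=\C^2$. We define $k$ to be the order of the subgroup of $A/W$ that preserves the orientation of the circle.

For a real flat $(F,\beta)$ in $\ch^n$, the integer $k$ of theorem~\ref{thm-criterion} is the one obtained in this way from the normal space to $F$, with $W=W_F$ and
\[
A=\{\gamma\in\Gamma:\gamma\text{ fixes $F$ pointwise and }\gamma\beta\gamma^{-1}\in\beta W_F\}.
\]

Let $PW\subset\SO(3)$ be the image of $W$ in its action on the sphere $PV$. The point group $PW\cup\beta PW$ is a finite subgroup of $\Or(3)$. Let $\rho$ be the number of reflections in it.

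\begin{lemma}
\label{lem-angle}
$\Theta=2\pi\rho/|PW|$.
\end{lemma}

\begin{proof}
Let $z$ be the number of scalars in $W$. An involution in $\beta W$ acts on $PV$ as a reflection. Conversely, each reflection in the point group is induced by exactly $z$ elements of $\beta W$. Such an element has scalar square and preserves a complex line. An antiunitary map of a line is an involution, so the scalar is $1$. Thus $K(W,\beta)$ is a union of $z\rho$ distinct real planes. Their unit circles meet in finitely many points, and $W$ acts freely on their union outside a finite set. So $\Theta=2\pi z\rho/|W|$, and $|W|=z|PW|$.
\end{proof}

Table~\ref{tab-angles} lists all the finite subgroups of $\Or(3)$ that contain a reflection, in Schoenflies notation, together with the resulting angles.

\begin{table}[ht]
\begin{tabular}{ccccc}
Point group&$PW$&$|PW|$&$\rho$&$\Theta$\\
\hline
$C_{mv}$&cyclic&$m$&$m$&$2\pi$\\
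$C_{mh}$&cyclic&$m$&$1$&$2\pi/m$\\
$D_{md}$&dihedral&$2m$&$m$&$\pi$\\
$T_d$&tetrahedral&$12$&$6$&$\pi$\\
$T_h$&tetrahedral&$12$&$3$&$\pi/2$\\
$I_h$&icosahedral&$60$&$15$&$\pi/2$\\
\hline
$D_{mh}$&dihedral&$2m$&$m+1$&$(m+1)\pi/m$\\
$O_h$&octahedral&$24$&$9$&$3\pi/4$\\
\hline
\end{tabular}
\medskip
\caption{The cone angle $\Theta$ at a real flat. Here $m\geq1$ in the cyclic cases and $m\geq2$ in the dihedral ones.}
\label{tab-angles}
\end{table}

\begin{proof}[Proof of theorem~\ref{thm-criterion}]
The link of the cone of a two-dimensional model is a circle of length $\Theta/k$ or an arc of length $\Theta/2k$. So the model is good if and only if $2\pi k/\Theta$ is an integer. In the first six rows of table~\ref{tab-angles} this always holds. For $D_{mh}$ it means that $m+1$ divides $2mk$, or equivalently $2k$. For $O_h$ it means that $3$ divides $k$, and we claim that this never happens. The octahedral group is a maximal finite subgroup of $\SO(3)$, so $A$ is generated by $W$ and scalars. If $\lambda\in A$ is a scalar then $\lambda^2\beta=\lambda\beta\lambda^{-1}\in\beta W$, so $\lambda^2\in W$. Hence $A/W$ is a $2$-group, proving the claim.

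By lemma~\ref{lem-slices}, $M$ is a hyperbolic orbifold if and only if all two-dimensional slices of the models of its tangent cones are good. Every real flat $(F,\beta)$ gives such a slice, at any point of $F\cap H_\beta$. Any other slice comes from a subspace lying in at most one mirror. Its point group is then $C_{mv}$, so it is good. This proves the criterion. The last assertion follows from lemma~\ref{lem-complete} and the uniformization of complete orbifolds.
\end{proof}

\section{Moduli of stable real cubic threefolds}
\label{sec-stable}

From now until section~\ref{sec-other} we take $\Gamma'=\PGamma'$, and we take $\RR$ to be the set of all complex reflections in $\PGamma$ whose mirror is nodal or chordal. We first identify the glued space $M$ with the real moduli space, and then find its anti-involutions and their stabilizers.

\subsection{The real period map}

\begin{theorem}
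\label{thm-period}
The period map induces a homeomorphism $\Mhat_s^\R\to M$. It carries $\moduli_s^\R$ onto the part $M^\circ$ of $M$ lying over $\ch^{10}-\HH_c$. It carries $\moduli_0^\R$ onto the part lying over $\ch^{10}-\HH$, by an isomorphism of real analytic orbifolds.
\end{theorem}

\begin{proof}
Let $X$ be the analytic space $G\bs Y=\PGamma\bs\ch^{10}$. It has two effective complex orbifold structures. The charts of the first, $X_1$, are transversals $S$ to the $G$-orbits at points $y\in Y$, with local groups $G_y$. The charts of the second, $X_2$, are the manifolds $W_x\bs U$, with $U$ as in \S\ref{subsec-local} and local groups $\PGamma_x/W_x$. The latter charts are compatible because $W_y$ is the stabilizer of $y$ in $W_x$ for $y\in U$.

We claim that $X_1=X_2$. The two structures have the same ramification index along every divisor of $X$. For the images of $\Delta$ and $E$ both indices are $1$, by lemma~\ref{lem-generic} and the choice of $\RR$. For the other divisors this is theorem~\ref{thm-complex}(3). Now let $U_1$ and $U_2$ be germs of charts of $X_1$ and $X_2$ at the same point, and let $U_3$ be the normalization of a component of $U_1\times_XU_2$. By the equality of indices, the finite maps $U_3\to U_j$ are unramified in codimension one. By purity of the branch locus they are isomorphisms of germs. This proves the claim.

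Define a \emph{real point} of this orbifold to be a point $u$ of a chart, together with a germ of an anti-involution that fixes $u$ and lifts $\kappa$, up to change of chart. We topologize the set of real points by taking as a neighborhood of $(u,\beta)$ the fixed-point set of $\beta$ near $u$, modulo the centralizer of $\beta$ in the local group. We compute this space in both atlases, using lemma~\ref{lem-conjugation}.

The group $G'=G\rtimes\langle\kappa\rangle$ acts properly on $Y$, and we may take the transversal $S$ at $y$ to be $G'_y$-invariant. The lifts of $\kappa$ to $S$ that fix $y$ are the antiholomorphic elements of $G'_y$, which acts faithfully on $S$. So the real points of $X_1$ are the $G$-orbits of pairs $(y,\beta)$, where $\beta$ is an anti-involution of $\cp^4$ fixing $y$. All anti-involutions of $\cp^4$ are conjugate to $\kappa$, because $5$ is odd, and the centralizer of $\kappa$ is $G^\R$. So the real points form the set $G^\R\bs Y^\R$. The topologies agree because $S^\kappa$ is a transversal to the $G^\R$-orbit of $y\in Y^\R$.

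The lifts of $\kappa$ to $W_x\bs U$ that fix its center are the antiholomorphic cosets $\alpha W_x$ in $\PGamma'_x$. Such a coset acts as an involution just if $\alpha^2\in W_x$. By lemma~\ref{lem-real-locus}(1) we may then take $\alpha\in\A$, and the fixed-point set modulo the centralizer is \eqref{eq-local}. So the real points of $X_2$ form the space $M$.

The last two assertions follow from theorem~\ref{thm-complex}(2) and the fact that $W_x$ is trivial for $x\notin\HH$.
\end{proof}

We write $H^{10}$ for the fixed-point set of the anti-involution $\chi$ of \eqref{eq-chi}, and $\PGamma_\chi$ for its stabilizer.

\begin{corollary}
\label{cor-one-class}
Every anti-involution in $\PGamma'$ is $\PGamma$-conjugate to $\chi$. There is a homeomorphism $\moduli_s^\R\cong\PGamma_\chi\bs(H^{10}-\HH_c)$, restricting to an isomorphism of real analytic orbifolds $\moduli_0^\R\cong\PGamma_\chi\bs(H^{10}-\HH)$.
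\end{corollary}

\begin{proof}
The cubics that are not stable form a proper closed subvariety of the discriminant, which is irreducible. So they have codimension at least $2$, and $P\forms_s^\R$ is connected. Hence $M^\circ\cong\moduli_s^\R$ is connected. By lemma~\ref{lem-mirrors} we have $\HH_{\rm ev}=\HH_c$. So lemma~\ref{lem-odd} expresses $M^\circ$ as a disjoint union with one term for each conjugacy class of anti-involutions. No term is empty, so there is only one.
\end{proof}

\subsection{The stabilizer of $H^{10}$}
Let $L$ be the $\Z$-lattice of $\chi$-invariant vectors in $\Lambda$, with the inner product $x\cdot y=h(x,y)/3$. Let $L_N=L\cap\theta\Lambda$ and $N=L_N/3L$. The next lemma justifies this notation.

\begin{lemma}
\label{lem-stabilizer}
$L$ is isometric to $\Z^{10,1}$, the subspace $N$ of $L/3L$ is maximal totally isotropic, and $\PGamma_\chi=\PGamma_N$.
\end{lemma}

\begin{proof}
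A basis of $L$ consists of the six $b_j$ with $j$ even and the five $\theta b_j$ with $j$ odd. The inner product is integral because $\theta\E\cap\R=3\Z$. Its determinant is $-3^6\cdot3^5/3^{11}=-1$, and $b_0^2=1$. So $L$ is odd unimodular of signature $(10,1)$, hence isometric to $\Z^{10,1}$. The space $N$ is spanned by the images of the five $\theta b_j$. It is totally isotropic because $h(\theta\Lambda,\theta\Lambda)\cap\R\subset9\Z$.

Suppose $\gamma\in\Aut\Lambda$ preserves $H^{10}$, so that $\gamma\chi\gamma^{-1}=u\chi$ for a unit $u$. Multiplying $\gamma$ by a unit $\lambda$ multiplies $u$ by $\lambda^2$, so we may suppose $u=\pm1$. The fixed spaces of $\chi$ and $-\chi$ in $\Lambda/\theta\Lambda$ have dimensions $6$ and $5$, so $u=1$. Therefore $\gamma$ preserves $L$ and $L_N$. Conversely, an isometry of $L$ that preserves $L_N$ also preserves the $\E$-span of $L$ and $\theta^{-1}L_N$, which is $\Lambda$.
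\end{proof}

\section{The discriminant in the real moduli space}
\label{sec-discriminant}

Here we work out how the mirrors meet $H^{10}$. The method is that of \cite[\S6]{ACT-real}, with one more case, because a root need not be proportional or orthogonal to its conjugate.

\begin{lemma}
\label{lem-discriminant}
In the notation of theorem~\ref{thm-stable}, $H^{10}\cap\HH=\HH^\R$ and $H^{10}\cap\HH_c=\HH_c^\R$.
\end{lemma}

\begin{proof}
Suppose the mirror of a root $r$ meets $H^{10}$, and put $r'=\chi r$. The mirrors of $r$ and $r'$ have the same intersection with $H^{10}$. So the span of $r$ and $r'$ is positive-definite, and $|h(r,r')|^2$ is $9$, $3$ or $0$. Multiplying $r$ by a unit $\lambda$ multiplies $h(r,r')$ by $\lambda^2$.

In the first case we may therefore suppose $r'=\pm r$. If $r'=r$ then $r\in L$ has $r^2=1$. If $r'=-r$ then $\theta r\in L_N$ has $(\theta r)^2=3$. These give types (a) and (b).

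In the second case we may suppose that $h(r,r')$ has real part $-3/2$. Then $r+r'\in L$ has $(r+r')^2=1$, so $r^\perp\cap H^{10}$ lies in a hyperplane of type (a).

In the third case put $u=\w r+\wbar r'$ and $v=\wbar r+\w r'$. These lie in $L$ and satisfy $u^2=v^2=2$, $u\cdot v=-1$ and $u-v=\theta(r-r')\in L_N$. So $r^\perp\cap H^{10}$ has type (c).

Conversely, a vector of type (a) is a root, and a vector of type (b) is $\theta$ times a root. If $u$ and $v$ are as in (c), then $\wbar v-\w u$ lies in $\theta\Lambda$ and has $h$-norm $9$. So it is $\theta$ times a root, whose mirror meets $H^{10}$ in $u^\perp\cap v^\perp$. This proves the first equality.

A root is chordal just if it is congruent to $\pm b_0$ modulo $\theta\Lambda$. If the mirror of such a root $r$ meets $H^{10}$, then we are in the first case, since distinct chordal mirrors are disjoint. The sign is $+$ because $\chi$ fixes $b_0$. Finally, $N^\perp=N\oplus\F_3\bar b_0$. So a norm $1$ vector of $L$ is a chordal root exactly when its image lies in $N^\perp$.
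\end{proof}

Corollary~\ref{cor-one-class} and lemmas~\ref{lem-stabilizer} and~\ref{lem-discriminant} prove theorem~\ref{thm-stable} for this particular $N$. The first lemma of the next section shows that the choice of $N$ does not matter.

\section{Volume}
\label{sec-volume}

\begin{lemma}
\label{lem-index}
$\Or(L)$ acts transitively on the maximal totally isotropic subspaces of $L/3L$, and $\PGamma_N$ has index $22408960$ in $\PO(L)$.
\end{lemma}

\begin{proof}
Since $L$ is indefinite and unimodular, strong approximation for the spin group \cite[Theorem 7.12]{PR} shows that the image of $\Or(L)$ in $\Or(L/3L)$ contains $\Omega_{11}(3)$. This group is transitive on the maximal totally isotropic subspaces. Their number is $\prod_{j=1}^5(3^j+1)=4\cdot10\cdot28\cdot82\cdot244$.
\end{proof}

By a formula of Ratcliffe and Tschantz \cite[Theorem 6]{RT}, the volume of $\PO(L)\bs H^{10}$ is
\[
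(2^5+1)\frac{\pi^5}{10!}\prod_{j=1}^5|B_{2j}|
=\frac{33\,\pi^5}{10!}\cdot\frac16\cdot\frac1{30}\cdot\frac1{42}\cdot\frac1{30}\cdot\frac5{66}
=\frac{\pi^5}{2^{13}\,3^8\,5^3\,7^2},
\]
where the $B_{2j}$ are Bernoulli numbers. The index in lemma~\ref{lem-index} is $2^8\cdot5\cdot7\cdot41\cdot61$, and $M-M^\circ$ has measure zero. Therefore
\begin{equation}
\label{eq-volume}
\operatorname{vol}(M)=\operatorname{vol}(\PGamma_N\bs H^{10})
=\frac{41\cdot61\,\pi^5}{2^5\,3^8\,5^2\,7}=\frac{2501\,\pi^5}{36741600}.
\end{equation}

\section{The lattice $\PGamma^\R$}
\label{sec-lattice}

We now include the chordal locus, and prove all of theorem~\ref{thm-blowup} except the statements about traces and nonarithmeticity.

\begin{theorem}
\label{thm-uniformization}
$M$ is isometric to $\PGamma^\R\bs H^{10}$ for a lattice $\PGamma^\R\subset\PO(10,1)$.
\end{theorem}

\begin{proof}
Let $(F,\beta)$ be a real flat. If $F$ lies in a chordal mirror, then by lemma~\ref{lem-mirrors} it lies in just one other mirror, orthogonal to the first. So $PW_F$ is cyclic. Otherwise $PW_F$ is generated by elements of order $3$. Then it has no subgroup of index $2$, so it is neither dihedral nor octahedral. Thus theorem~\ref{thm-criterion} applies, and $M$ is connected by corollary~\ref{cor-one-class}.
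\end{proof}

\subsection{The tiling of $H^{10}$}
Let $D$ be a component of $H^{10}-\HH_c^\R$ adjacent to $b_0^\perp$, and let $\PGamma_D$ be its stabilizer in $\PGamma_N$. The set $D$ is convex, and its boundary is a disjoint union of entire hyperplanes, which we call its walls. Since $M^\circ$ is connected, $M^\circ=\PGamma_D\bs D$.

Let $\pi:H^{10}\to M$ be the orbifold covering given by theorem~\ref{thm-uniformization}. The inclusion $\PGamma_D\bs D\to M$ is a local isometry by lemma~\ref{lem-odd}, hence an open embedding of hyperbolic orbifolds. As $D$ is simply connected, it lifts to a local isometry $D\to H^{10}$, which is the restriction of a global one. After conjugating $\PGamma^\R$ we may suppose that this lift is the inclusion. By continuity,
\begin{equation}
\label{eq-pi}
\pi(x)=[x,\chi]\qquad\text{for all }x\in\overline D.
\end{equation}
It follows that $D$ is a component of $\pi^{-1}(M^\circ)$, that its stabilizer in $\PGamma^\R$ is $\PGamma_D$, and that the other components are its translates.

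By corollary~\ref{cor-one-class}, $\pi(\overline D)=M$. So the complement of $\pi^{-1}(M^\circ)$ is the union of the $\PGamma^\R$-translates of the walls of $D$. These hyperplanes form a locally finite family, because $M-M^\circ$ is a finite union of geodesic pieces in each neighborhood \eqref{eq-local}. They are disjoint, because a hyperplane crossing a wall of $D$ would meet $D$. Consequently $\PGamma^\R$ is generated by $\PGamma_D$ and the elements that carry $D$ to a translate adjacent to $D$ across a wall.

\subsection{Matrices over $\Z[\sqrt3]$}
Let $\mathcal O=\Z[e^{2\pi i/12}]$, let $\mathcal O\Lambda$ be the $\mathcal O$-span of $\Lambda$ in $\Lambda\otimes_\E\C$, and let $\widehat L$ be the set of $\chi$-invariant vectors in $\mathcal O\Lambda$. It is a free $\Z[\sqrt3]$-module, with a basis consisting of the $b_j$ for $j$ even and the $ib_j$ for $j$ odd.

\begin{lemma}
\label{lem-integral}
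$\PGamma^\R$ preserves $\widehat L$.
\end{lemma}

\begin{proof}
This is clear for $\PGamma_D$. Suppose $\tau\in\Or(L\otimes\R)$ represents an element carrying $D$ to an adjacent translate. Then $\tau$ carries a wall $r^\perp$ of $D$ to a wall $s^\perp$ of $D$, where $r,s\in L$ are chordal roots, and $\tau r=\pm s$. By \eqref{eq-pi}, each point $x$ of the first wall has $[x,\chi]=[\tau x,\chi]$, so $\tau x=\gamma x$ for some $\gamma\in\Aut\Lambda$. Since $\Aut\Lambda$ is countable, a single $\gamma$ serves on an open subset of the wall.

Extend $\tau$ complex-linearly. On the complex hyperplane $r^\perp$ we then have $\tau=\lambda\gamma$ with $|\lambda|=1$. As $\tau$ commutes with $\chi$, the isometry $\gamma^{-1}\chi\gamma\chi$ of $\Lambda$ acts on $r^\perp$ by $\lambda^2$. So $\lambda^2$ is a unit of $\E$, and $\lambda$ is a unit of $\mathcal O$. Because $r$ and $s$ are chordal,
\[
\Lambda=\E r\oplus(\Lambda\cap r^\perp)=\E s\oplus(\Lambda\cap s^\perp).
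\]
Therefore $\tau$ preserves $\mathcal O\Lambda$, and hence $\widehat L$.
\end{proof}

\subsection{The discriminant in $\PGamma^\R\bs H^{10}$}
Let $\HH'$ be the preimage under $\pi$ of the complement of $\moduli_0^\R$. It is the union of the translates of the walls of $D$ and the preimage $Z$ of the part of $M$ lying over $\HH_\Delta$. By \eqref{eq-pi}, $Z\cap\overline D=\HH_\Delta\cap\overline D$. Nodal mirrors meet walls orthogonally. So near a point of a wall, $Z\cap\overline D$ consists of the points whose orthogonal projection to the wall lies in $Z$. The same holds in the translate of $\overline D$ on the other side. Hence $Z$ agrees with $\HH_\Delta\cap H^{10}$ on a neighborhood of $\overline D$.

Thus $Z$ is closed, and is locally a finite union of geodesic subspaces of dimensions $8$ and $9$. By analytic continuation, a geodesic subspace with a nonempty open subset in $Z$ lies entirely in $Z$. So $\HH'$ has the form stated in theorem~\ref{thm-blowup}. The orbifold $\PGamma^\R\bs(H^{10}-\HH')$ is $\PGamma_D\bs(D-\HH^\R)$, which is $\moduli_0^\R$ by theorem~\ref{thm-stable}.

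\section{Nonarithmeticity}
\label{sec-nonarith}

We identify $\PO(10,1)$ with $\SO(10,1)$, so that its elements have traces. Together with theorem~\ref{thm-period}, formula \eqref{eq-volume} and section~\ref{sec-lattice}, the following result completes the proof of theorem~\ref{thm-blowup}.

\begin{theorem}
\label{thm-nonarith}
The traces of the elements of $\PGamma^\R$ generate $\Q(\sqrt3)$, and $\PGamma^\R$ is not arithmetic.
\end{theorem}

\begin{proof}
Define $g\in\Aut\Lambda$ as follows. It fixes $b_0$. On each of the other three blocks of \eqref{eq-gram}, with basis $c_1,\dots,c_m$ ($m=4,4,2$), it acts by
\begin{equation}
\label{eq-g}
g\,c_j=(-1)^jc_{m+1-j}.
\end{equation}
This is an isometry because $\bar\theta=-\theta$. Since $m$ is even, $g$ anticommutes with $\chi$ on $\Lambda_{10}$. So $g\chi g^{-1}=-t\chi$, where $t$ is the reflection of order $2$ in $b_0$.

Let $x$ lie in the wall $b_0^\perp\cap H^{10}$ of $D$. Then $gx$ lies in $b_0^\perp$ and is fixed by $t\chi$, so it lies in the same wall. Since $t\in W_{gx}$,
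\[
[x,\chi]=[gx,t\chi]=[gx,\chi].
\]
By \eqref{eq-pi}, $\pi(x)=\pi(gx)$. As $\PGamma^\R$ is countable, some $\tau\in\PGamma^\R$ agrees with $g$ on an open subset of the wall, and hence on the whole wall.

Put $L_{10}=L\cap\Lambda_{10}$. The map $\theta g$ commutes with $\chi$ on $\Lambda_{10}$, so it restricts to a nonzero endomorphism $B$ of the $\Z$-lattice $L_{10}$, multiplying inner products by $3$. The action of $g$ on the wall is that of the isometry $B/\sqrt3$. Therefore $\tau$ is represented on $\R b_0\oplus(L_{10}\otimes\R)$ by
\[
(\pm1)\oplus\frac{B}{\sqrt3}.
\]
Let $\gamma$ run over the isometries of $L_{10}$ that preserve $N$ and each half of the light cone. Then $1\oplus\gamma$ preserves the wall and each of its sides, so it lies in $\PGamma_D$. These $\gamma$ form a nonuniform lattice in $\Or(9,1)$. By the Borel density theorem they act irreducibly on $L_{10}\otimes\C$, so they span its endomorphism algebra. Hence the integer $\Tr(B\gamma)$ is nonzero for some $\gamma$. Up to sign, the trace of $\tau\circ(1\oplus\gamma)$ is then the irrational number $\pm1+\Tr(B\gamma)/\sqrt3$. With lemma~\ref{lem-integral} this proves the first claim.

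We have also seen that $\PGamma^\R$ contains parabolic elements, so it is nonuniform. A nonuniform arithmetic lattice in $\SO(10,1)$ is commensurable with a conjugate of $\SO(q,\Z)$, for a rational quadratic form $q$ \cite[\S6.4]{morris}. It then lies in the same conjugate of the commensurator of $\SO(q,\Z)$. Since $\SO(q)$ is an adjoint group, this commensurator is $\SO(q,\Q)$ \cite{borel}. So all the traces of such a lattice are rational, and $\PGamma^\R$ is not arithmetic.
\end{proof}

\begin{remark}
For cubic surfaces, several different arithmetic groups contribute pieces, in the spirit of Gromov and Piatetski-Shapiro \cite{GPS}. Here there is a single arithmetic piece, whose boundary is folded onto itself by an isometry with irrational matrix. The effect of such gluing maps on trace fields has been studied by Mila \cite{mila}.
\end{remark}

\section{Binary forms and plane quartics}
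\label{sec-other}

We end with the two other applications mentioned in the introduction. A binary form of degree $12$ is stable if its roots have multiplicity at most $5$.

\begin{theorem}
\label{thm-twelve}
The space of stable real binary forms of degree $12$, modulo scalars and $\PGL(2,\R)$, is homeomorphic to the quotient of $H^9$ by an arithmetic lattice. This lattice contains, with index $2$, the stabilizer in $\PO(\Z^{9,1})$ of a maximal totally isotropic subspace of $\F_3^{10}$.
\end{theorem}

\begin{proof}
The singular curve of a real chordal cubic is a real conic, which may or may not have real points, embedded by the square of its anticanonical bundle. In each case the stable real $12$-tuples form a connected open subset of $\rp^{12}$. So $G^\R\bs E^\R$ has two components, and the space in the theorem is one of them. On it the $12$-tuples with a multiple point have codimension $1$. On the other they have codimension $2$, since there multiple points come in conjugate pairs.

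By theorem~\ref{thm-period}, $G^\R\bs E^\R$ is the part of $M$ over $\HH_c$. The chordal mirrors are disjoint and all equivalent to $b_0^\perp$. The stabilizer of $b_0^\perp$ in $\PGamma'$ acts on it as the group of all projective linear and antilinear isometries of $\Lambda_{10}$, and the kernel $\Z/6$ consists of the identity and the reflections in $b_0$. By lemma~\ref{lem-mirrors}, for $x\in b_0^\perp$ the group $W_x$ is the product of this kernel and a group generated by reflections of order $3$ in roots of $\Lambda_{10}$. So this part of $M$ is the glued space of $\Lambda_{10}$ and these reflections. By lemma~\ref{lem-odd}, one of its components is the quotient of $H^9=b_0^\perp\cap H^{10}$ by its stabilizer in the projective isometry group of $\Lambda_{10}$. The nodal mirror $b_2^\perp$ meets $H^9$ in codimension $1$, so this is the component we want.

As in lemma~\ref{lem-stabilizer}, each element of the stabilizer is represented by an isometry that commutes or anticommutes with $\chi$, and those that commute form the stabilizer of $N$ in $\PO(L_{10})$. The isometry \eqref{eq-g} anticommutes, so the index is $2$. Finally, $L_{10}$ is unimodular and $b_2^2=1$, so $L_{10}\cong\Z^{9,1}$.
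\end{proof}

For plane quartics, consider the lattice over $\Z[i]$ with inner product matrix
\[
\begin{pmatrix}2&-1-i\\-1+i&2\end{pmatrix}^{\oplus3}\oplus(-2).
\]
Let $\Gamma'$ be its projective group of linear and antilinear isometries, and $\RR$ the set of reflections of order $4$ in its vectors of norm $2$. Heckman and Rieken \cite[Theorem 1.1]{HR}, who use the opposite sign, identify the moduli space of smooth real plane quartics with the part of the glued space $M$ that lies over no mirror.

\begin{theorem}
\label{thm-quartics}
The glued space for real plane quartics is not a hyperbolic orbifold.
\end{theorem}

\begin{proof}
Let $\beta$ be the antilinear isometry that exchanges the two basis vectors in each $2\times2$ block and fixes the last basis vector. Let $F$ be the subspace of $\ch^6$ orthogonal to the first block. Then $(F,\beta)$ is a real flat. The two basis vectors of the block are neither proportional nor orthogonal. So $PW_F$ contains rotations of order $4$ about two different axes, and must be octahedral. The point group is $O_h$, and theorem~\ref{thm-criterion} applies.
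\end{proof}

\end{document}
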